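\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\rg}{\mathrm{g}}
\newcommand{\ri}{\mathrm{i}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
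\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{alenumerate}{\begin{enumerate}[label={\textup{(\alph*)}}]}{\end{enumerate}}

\title{Curves of odd degree on intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a very general $d$-dimensional complete intersection of~$k$ quadrics contains a curve of odd degree
if and only if it contains a line, that is, if and only if~$k \le 2d-2$.
In every dimension~$d \ge 3$ this determines exactly when the integral Hodge conjecture for curves holds on these varieties.
The counterexamples can be written down over~$\QQ$.

More generally, we prove a divisibility theorem for the degrees of subvarieties of any dimension
in a very general intersection of sufficiently many hypersurfaces of arbitrary degrees.
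It implies that the integral Hodge conjecture fails for the very general Fano fivefold cut out by five quadrics,
and for the very general intersection of~$k$ quadrics whenever~$7 \le d \le 2k-3$.

As an application, we compute the Witt index of the generic member of a very general linear system of~$k$ quadrics
in~$n$ variables for~$4n < 7k + 12$.
\end{abstract}

\maketitle

\section{Introduction}

A linear system of quadrics~$U \subset \Sym^2V^\vee$, where~$\dim(U) = k$ and~$\dim(V) = n$,
gives rise to two geometric objects: the base locus~$X_U \subset \P(V)$ and a family of quadrics over~$\P(U)$.
Kuznetsov~\cite{K08} compared them by means of the sheaf of even Clifford algebras of the family.
In~\cite{K25} he showed that when~$X_U$ is empty this sheaf defines a noncommutative variety, a Clifford space,
which has much in common with a projective space.

One feature of the empty case is that the {\sf generic quadric} of the system,
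i.e., the tautological quadratic form~$\bq_U$ over the function field of~$\P(U)$, is anisotropic.
This follows, for instance, from the theorem of Aubry and Lemaire~\cite{AL85},
by which the graded Clifford algebra of an empty intersection has no zero divisors.
On the other hand, a linear space~$\P^j \subset X_U$ splits off~$j+1$ hyperbolic planes from~$\bq_U$,
and hence a matrix factor from its Clifford algebra.
Are linear spaces the only source of hyperbolic planes?
For pencils the answer is positive by the theorem of Amer and Brumer~\cite{A76,B78}.
For larger systems, $j+1$ hyperbolic planes only produce a $j$-dimensional subvariety of~$X_U$ of \emph{odd degree}
(see~\cite{CTL10} for~$j = 0$ and Proposition~\ref{prop:witt} in general).
So one has to decide when such subvarieties exist.

This is an instance of a classical problem.
For a projective scheme~$X \subset \P^M$ and~$j \le \dim(X)$ set
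\begin{equation*}
\rg_j(X) \coloneqq \gcd\big\{ \deg(W) \ \big|\ \text{$W \subset X$ is a subvariety of dimension~$j$} \big\}.
\end{equation*}
If~$X$ is a smooth complex complete intersection of dimension~$d > 2j$, then by the Lefschetz theorem
the degree identifies~$\rH^{2d-2j}(X,\ZZ)$ with~$\ZZ$, and this group consists of Hodge classes.
Therefore,
\begin{equation}
\label{eq:hodge}
\rH^{2d-2j}(X,\ZZ) \big/ \{ \text{algebraic classes} \} \cong \ZZ/\rg_j(X),
\end{equation}
and the integral Hodge conjecture for $j$-dimensional cycles says that~$\rg_j(X) = 1$.
Griffiths and Harris~\cite{GH85} conjectured that~$\rg_1(X) = \deg(X)$
for a very general threefold~$X \subset \P^4$ of degree at least~$6$, which is the range where~$X$ has no lines.
Koll\'ar~\cite{Ko92} found the first hypersurfaces with~$\rg_1(X) > 1$,
Totaro~\cite{T13}, following Hassett and Tschinkel, gave examples over number fields by reduction modulo a prime,
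and Paulsen~\cite{P22} proved the Griffiths--Harris prediction for a set of degrees of positive density.
Chen, Church, and Zhao~\cite{CCZ24} showed that curves on a general complete intersection~$X$ of large multidegree
have degree at least~$\deg(X)$.
These results require equations of large degree, far from the point where lines disappear.

\subsection{Curves}

For intersections of quadrics we find the exact boundary, in every dimension.

\begin{theorem}
\label{thm:curves}
Let~$X \subset \P^{d+k}$ be a very general complex complete intersection of~$k \ge 1$ quadrics, where~$d = \dim(X) \ge 1$.
The following conditions are equivalent\textup:
\begin{alenumerate}
\item\label{it:ineq} $k \le 2d - 2$\textup;
\item\label{it:line} $X$ contains a line\textup;
\item\label{it:odd} $X$ contains a curve of odd degree.
\end{alenumerate}
If~$d \ge 3$ they are also equivalent to
\begin{alenumerate}
\setcounter{enumi}{3}
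\item\label{it:hodge} the integral Hodge conjecture holds for~$\rH^{2d-2}(X,\ZZ)$.
\end{alenumerate}
\end{theorem}

The essential implication is~\ref{it:odd}$\,\Rightarrow\,$\ref{it:ineq}, and it comes from an explicit statement.
For~$a \ge 1$ consider the quadratic forms in~$x_0, \dots, x_d$ defined by
\begin{equation}
\label{eq:qa}
q_a(x) \coloneqq \sum_{\substack{0 \le i < l \le d \\ i + l = a}} x_i x_l;
\end{equation}
note that~$q_a = 0$ for~$a \ge 2d$.

\begin{theorem}
\label{thm:explicit}
Let~$k \ge 2d - 1$ and let~$F_1, \dots, F_k$ be any quadratic forms with integer coefficients
in the variables~$x_0, \dots, x_d, z_1, \dots, z_k$.
Then every complex curve on the scheme
\begin{equation}
\label{eq:explicit}
\big\{ z_a^2 - q_a(x) + 2F_a(x,z) = 0, \quad 1 \le a \le k \big\} \subset \P^{d+k}
\end{equation}
has even degree.
\end{theorem}

For general~$F_a$ the scheme~\eqref{eq:explicit} is a smooth complete intersection,
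and the only constraint on its equations is a congruence modulo~$2$.
Thus, for~$d \ge 3$ and~$k \ge 2d-1$ the integral Hodge conjecture fails
for a \emph{positive proportion} of all intersections of~$k$ quadrics in~$\P^{d+k}$ with integer coefficients.
The first case is a threefold of degree~$32$ in~$\P^8$, see Example~\ref{ex:threefold}.

\subsection{Higher dimensions and higher degrees}

The same mechanism works for subvarieties of any dimension and for equations of any degree.
Given a prime~$p$ and integers~$1 \le j \le d$, we set
\begin{equation}
\label{eq:ell-r}
\ell \coloneqq \binom{p+j}{j} - j,
\qquad
r \coloneqq \left\lfloor \frac{\ell}{\ell-1}\,(d-j) \right\rfloor + 1.
\end{equation}

\begin{theorem}
\label{thm:general}
Let~$X \subset \P^{d+k}$ be a very general complex complete intersection of multidegree~$(m_1, \dots, m_k)$,
and let~$e_1 \ge e_2 \ge \dots \ge e_k$ be the $p$-adic valuations of the~$m_a$, arranged in decreasing order.
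Then the degree of every $j$-dimensional subvariety of~$X$ is divisible by
\begin{equation*}
p^{\,e_r + e_{2r} + \dots + e_{tr}},
\qquad\text{where~$t = \lfloor k/r \rfloor$.}
\end{equation*}
\end{theorem}

For curves we have~$\ell = p$, so~$r = 2d-1$ if~$p = 2$, and~$r = d$ if~$p > d$.
In particular, the degree of every curve on a very general intersection of~$k$ quadrics
is divisible by~$2^{\lfloor k/(2d-1) \rfloor}$,
so that the group~\eqref{eq:hodge} grows exponentially with the codimension.
For~$j \ge 2$ the theorem also reaches Fano varieties; recall that an intersection of~$k$ quadrics is Fano when~$k \le d$.

\begin{corollary}
\label{cor:quadrics}
Let~$X$ be a very general complex complete intersection of~$k$ quadrics of dimension~$d$.
If~$1 \le j \le d$ and
\begin{equation}
\label{eq:bound}
k > \left(1 + \frac{2}{j(j+1)}\right)(d - j),
\end{equation}
then every $j$-dimensional subvariety of~$X$ has even degree.
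In particular, the integral Hodge conjecture fails for~$X$ in each of the following cases\textup:
\begin{alenumerate}
\item\label{it:fivefold} $k = d = 5$, where~$X \subset \P^{10}$ is a Fano fivefold\textup;
\item\label{it:range} $7 \le d \le 2k - 3$.
\end{alenumerate}
\end{corollary}

\subsection{The generic quadric}

Now we return to the initial question.
We denote by~$\ri(U)$ the Witt index of~$\bq_U$, i.e., the maximal dimension of a totally isotropic subspace
defined over the function field of~$\P(U)$.

\begin{theorem}
\label{thm:witt}
Let~$U \subset \Sym^2V^\vee$ be a very general subspace of dimension~$k \ge 1$, and assume that~$n = \dim(V)$ satisfies~$4n < 7k + 12$.
Then
\begin{equation*}
\ri(U) =
\begin{cases}
0, & \text{if~$n \le k$,}\\
1, & \text{if~$k < n < \tfrac32 k + 2$,}\\
2, & \text{if~$n \ge \tfrac32 k + 2$.}
\end{cases}
\end{equation*}
In each case a maximal totally isotropic subspace of~$\bq_U$ is provided by a linear space in~$X_U$.
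\end{theorem}

The first case is that of Clifford spaces; the other two extend the Amer--Brumer theorem
to very general systems of any dimension in the stated range.

\subsection{The method and its limits}

We specialize~$X$ to a purely inseparable covering of~$\P^d$ in characteristic~$p$.
Such coverings were introduced into birational geometry by Koll\'ar~\cite{Ko95},
and bounding~$\rg_j$ by specialization is the method of~\cite{Ko92} and~\cite{T13}.
The point here is to extract so many roots that \emph{every} subvariety of a given dimension is moved inseparably by the covering.
For quadrics and curves this happens exactly when lines disappear.

The theorems fall short of what one expects in two respects.
By analogy with~\cite{GH85}, one expects that~$\rg_1(X) = 2^k$ as soon as~$k \ge 2d-1$; we only obtain the divisor~$2^{\lfloor k/(2d-1) \rfloor}$.
Furthermore, we do not know if a very general intersection of quadrics containing no~$\P^j$
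can contain a $j$-dimensional subvariety of odd degree when~$j \ge 2$;
the method says nothing for~$j \le d - k$.

\subsection*{Conventions}

Varieties and curves are integral and are defined over an algebraically closed field.
A property holds for a {\sf very general} point of a complex variety
if it holds outside of a countable union of proper closed subsets.
We write~$\kk$ for an algebraic closure of~$\FF_p$.

\section{Radical coverings}

In this section we reduce the problem to a statement about $p$-th powers in function fields.

\subsection{Specialization}

Fix degrees~$m_1, \dots, m_k$ and let~$\AA$ be the affine space over~$\ZZ$
that parameterizes tuples~$f = (f_1, \dots, f_k)$ of forms of these degrees on~$\P^{d+k}$.
We denote by~$\cX \subset \P^{d+k} \times \AA$ the universal zero scheme and by~$X_f$ its fibers.
The following principle is well known, cf.~\cite{Ko92,T13}.
We include a proof to emphasize that the special fiber is allowed to be non-reduced.

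\begin{proposition}
\label{prop:specialization}
Let~$\bar{f} \in \AA(\kk)$ and~$1 \le j \le d$.
Then~$\rg_j(X_{\bar{f}})$ divides the degree of every $j$-dimensional complex subvariety of~$X_f$ in each of the following cases\textup:
\begin{alenumerate}
\item\label{it:very-general} $f \in \AA(\CC)$ is very general\textup;
\item\label{it:lift} $f \in \AA(R)$ for a subring~$R \subset \CC$, and some homomorphism~$R \to \kk$ takes~$f$ to~$\bar{f}$.
\end{alenumerate}
\end{proposition}

\begin{proof}
For a polynomial~$P \in \QQ[t]$ let~$B_P \subset \AA$ be the image of the relative Hilbert scheme
of subschemes of the fibers of~$\cX \to \AA$ with Hilbert polynomial~$P$.
This Hilbert scheme is projective over~$\AA$, hence~$B_P$ is closed.

Assume that the leading term of~$P$ is~$\delta\, t^j/j!$, where~$\delta$ is an integer not divisible by~$\rg_j(X_{\bar{f}})$.
If a subscheme has Hilbert polynomial~$P$, then~$\delta$ is an integral linear combination
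of the degrees of its $j$-dimensional components.
Therefore, $\bar{f} \notin B_P$.

It follows that~$B_P$ does not contain the generic point of the integral scheme~$\AA$,
so~$B_P(\CC)$ is a proper closed subset of~$\AA(\CC)$.
Since there are countably many~$P$, this proves~\ref{it:very-general}.
Similarly, in case~\ref{it:lift} the preimage of~$B_P$ under~$f \colon \Spec(R) \to \AA$ is a proper closed subset.
So it does not contain the generic point of~$\Spec(R)$, and hence~$f \notin B_P(\CC)$.
\end{proof}

\subsection{Degrees on a covering}

Let~$Y \subset \P^M$ be a closed subscheme over~$\kk$ and let~$f_1, \dots, f_r$ be forms
of positive degrees~$m_1, \dots, m_r$ in the homogeneous coordinates~$x_0, \dots, x_M$.

\begin{definition}
The {\sf radical covering} of~$Y$ associated with~$f_1, \dots, f_r$ is the subscheme
\begin{equation*}
Y' \subset \P^{M+r}
\end{equation*}
defined in the coordinates~$x_0, \dots, x_M, z_1, \dots, z_r$ by the equations of~$Y$
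and the equations~$z_a^{m_a} = f_a(x)$, $1 \le a \le r$.
\end{definition}

The coordinates~$x_i$ have no common zero on~$Y'$,
so the linear projection induces a finite surjective morphism~$\pi \colon Y' \to Y$ with~$\pi^*\cO(1) \cong \cO(1)$.
If~$W' \subset Y'$ is a subvariety and~$W = \pi(W')$, the projection formula gives
\begin{equation}
\label{eq:projection}
\deg(W') = [\kk(W') : \kk(W)] \cdot \deg(W).
\end{equation}
In particular, $\rg_j(Y)$ always divides~$\rg_j(Y')$.

We say that a form~$f$ whose degree~$m$ is divisible by~$p$ is a {\sf $p$-th power on a subvariety}~$W \subset \P^M$
if~$f/x^m \in \kk(W)^p$, where~$x$ is a linear form that does not vanish identically on~$W$.
This does not depend on the choice of~$x$.

\begin{lemma}
\label{lem:covering}
Assume that all~$m_a$ are divisible by~$q = p^e$, where~$e \ge 1$,
and that~$Y$ has no $j$-dimensional subvariety on which all the~$f_a$ are $p$-th powers.
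Then~$q \cdot \rg_j(Y)$ divides~$\rg_j(Y')$.
\end{lemma}

\begin{proof}
Let~$W' \subset Y'$ be a subvariety of dimension~$j$ and let~$W = \pi(W')$.
By assumption, there is an index~$a$ such that~$g \coloneqq f_a/x^{m_a}$ is not a $p$-th power in~$\kk(W)$.
Then the polynomial~$T^q - g$ is irreducible over~$\kk(W)$.
On the other hand, it has the root~$(z_a/x)^{m_a/q}$ in~$\kk(W')$.
Therefore, $q$ divides~$[\kk(W') : \kk(W)]$, and it remains to apply~\eqref{eq:projection}.
\end{proof}

\section{Curves on intersections of quadrics}

In this section we prove Theorems~\ref{thm:curves} and~\ref{thm:explicit}. Throughout, $p = 2$.

\subsection{The special quadrics}

In characteristic~$2$ the polar form of a quadric is alternating, so it can be evaluated on a line,
and a quadric that is a square on a curve has its polar form vanishing on the tangent lines.
The quadrics~\eqref{eq:qa} are chosen so that their polar forms have no common zero on the Grassmannian of lines.

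\begin{lemma}
\label{lem:squares}
There is no curve~$C \subset \P^d$ over~$\kk$ on which all of~$q_1, \dots, q_{2d-1}$ are squares.
\end{lemma}

\begin{proof}
Choose a coordinate~$x_s$ that does not vanish identically on~$C$ and a nonzero $\kk$-derivation~$\partial$ of~$\kk(C)$.
Set~$\xi_i \coloneqq x_i/x_s$ and~$\eta_i \coloneqq \partial\xi_i$.
The~$\xi_i$ generate~$\kk(C)$, so not all~$\eta_i$ are zero; on the other hand, $\xi_s = 1$ and~$\eta_s = 0$.
Hence the matrix
\begin{equation*}
\begin{pmatrix} \xi_0 & \xi_1 & \dots & \xi_d \\ \eta_0 & \eta_1 & \dots & \eta_d \end{pmatrix}
\end{equation*}
has rank~$2$ over~$\kk(C)$.
For~$i < l$ let~$\Delta_{il} \coloneqq \xi_i\eta_l - \xi_l\eta_i$ be its minors.
Since the characteristic is~$2$,
\begin{equation}
\label{eq:derivative}
\partial\big(q_a(\xi)\big) = \sum_{i < l,\ i + l = a} \Delta_{il}.
\end{equation}
Let~$i_0$ be the index of the first nonzero column, and let~$l_0 > i_0$ be the index of the first column not proportional to it.
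Then~$\Delta_{i_0l_0} \ne 0$, while~$\Delta_{il} = 0$ if~$i < i_0$ or~$l < l_0$.
Therefore, for~$a = i_0 + l_0 \le 2d-1$ the right side of~\eqref{eq:derivative} equals~$\Delta_{i_0l_0}$.
As~$\partial$ annihilates squares, $q_a$ is not a square on~$C$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:explicit}}]
The reduction of~\eqref{eq:explicit} modulo~$2$ is the radical covering~$X_0$ of~$\P^d$
associated with the quadratic forms~$q_1, \dots, q_k$.
Since~$k \ge 2d-1$, Lemmas~\ref{lem:squares} and~\ref{lem:covering} show that~$\rg_1(X_0)$ is even.
Now we apply Proposition~\ref{prop:specialization}\ref{it:lift} with~$R = \ZZ$.
\end{proof}

\begin{example}
\label{ex:threefold}
Let~$d = 3$ and~$k = 5$. The scheme~$X_0 \subset \P^8$ is given by
\begin{equation*}
z_1^2 = x_0x_1, \quad
z_2^2 = x_0x_2, \quad
z_3^2 = x_0x_3 + x_1x_2, \quad
z_4^2 = x_1x_3, \quad
z_5^2 = x_2x_3.
\end{equation*}
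Any smooth intersection of five quadrics over~$\QQ$ with this reduction modulo~$2$
is a threefold of degree~$32$ on which the generator of~$\rH^4(X,\ZZ)$ is not algebraic.
\end{example}

\begin{remark}
The support of~$X_0$ is the image of the map~$\xi \mapsto (\xi_0^2 : \dots : \xi_d^2 : q_1(\xi) : \dots : q_k(\xi))$,
which is a projection of the second Veronese embedding of~$\P^d$.
The fact that varieties of Veronese type can be set-theoretic complete intersections in positive characteristic
is known in toric geometry, see~\cite{BMT00}.
\end{remark}

\subsection{Lines}

The next lemma is classical (see~\cite{DM98}); we recall the short computation.

\begin{lemma}
\label{lem:lines}
If~$k \le 2d-2$, every intersection of~$k$ quadrics in~$\P^{d+k}$ contains a line.
\end{lemma}

\begin{proof}
Let~$\cU$ be the tautological bundle on~$\Gr(2,d+k+1)$ and let~$\rc_i \coloneqq \rc_i(\cU^\vee)$.
The lines on the intersection are the zeros of a section of~$(\Sym^2\cU^\vee)^{\oplus k}$,
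and the top Chern class of this bundle is~$(4\rc_1\rc_2)^k$.
The class~$\rc_2^k$ is represented by a subvariety~$\Gr(2,d+1)$ of dimension~$2d-2 \ge k$, and~$\rc_1$ is ample.
Thus the top Chern class is nonzero, so the section has a zero.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:curves}}]
The implication~\ref{it:ineq}$\,\Rightarrow\,$\ref{it:line} is Lemma~\ref{lem:lines},
and~\ref{it:line}$\,\Rightarrow\,$\ref{it:odd} is obvious.
If~$k \ge 2d-1$, we have seen that~$\rg_1(X_0)$ is even,
so~$\rg_1(X)$ is even by Proposition~\ref{prop:specialization}\ref{it:very-general};
this proves~\ref{it:odd}$\,\Rightarrow\,$\ref{it:ineq}.
Finally, a curve section of~$X$ has degree~$2^k$, so~$\rg_1(X)$ is a power of~$2$.
Hence~\ref{it:odd} is equivalent to~$\rg_1(X) = 1$, and for~$d \ge 3$ this is equivalent to~\ref{it:hodge} by~\eqref{eq:hodge}.
\end{proof}

\section{Frobenius jets}

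In this section we prove Theorem~\ref{thm:general}.
The tangent lines that appeared in Lemma~\ref{lem:squares} are replaced by larger infinitesimal subschemes
on which all $p$-th powers are constant, and the explicit choice of forms is replaced by a dimension count.

\subsection{The jet space}

Fix a prime~$p$ and an integer~$j \ge 1$, and consider the local algebra
\begin{equation*}
A \coloneqq \kk[s_1, \dots, s_j] \Big/ \Big( (s_1^p, \dots, s_j^p) + (s_1, \dots, s_j)^{p+1} \Big)
\end{equation*}
with maximal ideal~$\fm$.
It has a basis formed by the monomials of degree at most~$p$ other than the~$s_i^p$,
so~$\dim(A)$ is the integer~$\ell$ of~\eqref{eq:ell-r}. Moreover,
\begin{equation}
\label{eq:properties}
\dim(\fm/\fm^2) = j,
\qquad
\fm^{p+1} = 0,
\qquad\text{and}\qquad
\alpha^p \in \kk \quad\text{for all~$\alpha \in A$.}
\end{equation}

\begin{definition}
A {\sf Frobenius jet} on a smooth affine $\kk$-variety~$S$ is a closed embedding~$\phi \colon \Spec(A) \hookrightarrow S$ over~$\kk$.
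\end{definition}

The morphisms~$\Spec(A) \to S$ are parameterized by a Weil restriction,
which local \'etale coordinates identify, Zariski locally over~$S$, with~$S \times \fm^{\dim(S)}$.
The closed embeddings form an open subset~$J(S)$, defined by the surjectivity of the cotangent map.
Thus, if~$\dim(S) \ge j$, then~$J(S)$ is a nonempty smooth variety and
\begin{equation}
\label{eq:dim-jets}
\dim J(S) = \ell \cdot \dim(S).
\end{equation}
If~$S' \subset S$ is a smooth affine locally closed subvariety, then~$J(S')$ embeds into~$J(S)$.

\begin{proposition}
\label{prop:jets}
Let~$Y \subset \P^M$ be a closed subscheme over~$\kk$ of dimension~$d \ge j$,
and let~$m_1, \dots, m_r$ be positive multiples of~$p$. Assume that
\begin{equation}
\label{eq:count}
r(\ell - 1) > \ell(d - j).
\end{equation}
If~$f_1, \dots, f_r$ are general forms of degrees~$m_1, \dots, m_r$,
then~$Y$ has no $j$-dimensional subvariety on which all the~$f_a$ are $p$-th powers.
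\end{proposition}

\begin{proof}
We decompose~$Y_{\mathrm{red}}$ into finitely many smooth affine locally closed subvarieties~$S$,
each contained in a standard chart~$\{x \ne 0\}$ of~$\P^M$.
The generic point of any subvariety of~$Y$ lies in one of them.
So it is enough to fix~$S$ with~$\dim(S) \ge j$ and to exclude the subvarieties whose generic point lies in~$S$.

Let~$\phi \in J(S)$.
The affine linear functions on the chart that vanish at the support of~$\phi$ generate the maximal ideal of this point,
so their pullbacks generate~$\fm$.
Since~$\fm^{p+1} = 0$ and~$m_a \ge p$, it follows that the linear map
\begin{equation*}
\rH^0(\P^M, \cO(m_a)) \to A,
\qquad
f \mapsto \phi^*(f/x^{m_a})
\end{equation*}
is surjective.
Now set~$\mathsf{F} \coloneqq \bigoplus_{a=1}^r \rH^0(\P^M, \cO(m_a))$ and consider the incidence variety
\begin{equation*}
I \coloneqq \big\{ (\phi, f_1, \dots, f_r) \in J(S) \times \mathsf{F} \ \big|\ \phi^*(f_a/x^{m_a}) \in \kk \text{ for all~$a$} \big\}.
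\end{equation*}
By the above surjectivity, $I$ is a vector subbundle of corank~$r(\ell-1)$ in the trivial bundle over~$J(S)$.
Using~\eqref{eq:dim-jets} and~\eqref{eq:count} we obtain
\begin{equation*}
\dim(I) \le \ell d + \dim(\mathsf{F}) - r(\ell - 1) < \dim(\mathsf{F}) + \ell j.
\end{equation*}
Therefore, the fiber of~$I$ over a general point of~$\mathsf{F}$ is empty or has dimension less than~$\ell j$.

On the other hand, assume that all~$f_a$ are $p$-th powers on a $j$-dimensional subvariety~$W$ with generic point in~$S$.
Choose a nonempty smooth affine open subset~$W^\circ \subset W \cap S$
on which the $p$-th roots of all the functions~$f_a/x^{m_a}$ are regular.
By~\eqref{eq:properties} these functions are constant on every Frobenius jet of~$W^\circ$.
So the fiber of~$I$ over~$(f_1, \dots, f_r)$ contains~$J(W^\circ)$, which has dimension~$\ell j$ by~\eqref{eq:dim-jets}.
Hence the tuple~$(f_1, \dots, f_r)$ is not general.
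\end{proof}

\subsection{The tower}

Proposition~\ref{prop:jets} imposes no condition on the singularities of~$Y$, and so it can be iterated.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:general}}]
We order the degrees so that~$e_a$ is the $p$-adic valuation of~$m_a$.
The integer~$r$ of~\eqref{eq:ell-r} is the least one that satisfies~\eqref{eq:count}.
Starting from~$Y_0 = \P^d$ over~$\kk$, we construct schemes~$Y_s \subset \P^{d+sr}$ of dimension~$d$ for~$1 \le s \le t$,
where~$Y_s$ is a radical covering of~$Y_{s-1}$ associated with forms of degrees
\begin{equation*}
m_{(s-1)r+1},\ \dots,\ m_{sr}.
\end{equation*}
All these degrees are divisible by~$p^{e_{sr}}$.
If~$e_{sr} > 0$ we choose the forms as in Proposition~\ref{prop:jets}, and otherwise we choose them arbitrarily.
By Lemma~\ref{lem:covering} in the first case and by~\eqref{eq:projection} in the second,
$p^{e_{sr}} \cdot \rg_j(Y_{s-1})$ divides~$\rg_j(Y_s)$.

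Finally, let~$Y \subset \P^{d+k}$ be any radical covering of~$Y_t$ associated with forms of the remaining~$k - tr$ degrees.
Then~$Y$ is the zero scheme of~$k$ forms of degrees~$m_1, \dots, m_k$,
and~$\rg_j(Y)$ is divisible by~$p^{e_r + \dots + e_{tr}}$.
We conclude by Proposition~\ref{prop:specialization}\ref{it:very-general}.
\end{proof}

\begin{remark}
The equations of~$Y$ lift to the ring of integers of a number field, and the lifts are Zariski dense in~$\AA$.
So, by Proposition~\ref{prop:specialization}\ref{it:lift}, the conclusion of Theorem~\ref{thm:general}
also holds for a Zariski dense set of smooth complete intersections defined over a number field.
\end{remark}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:quadrics}}]
For~$p = 2$ we have~$\ell = 1 + j(j+1)/2$, so~\eqref{eq:bound} is equivalent to~$k \ge r$,
and the first claim follows from Theorem~\ref{thm:general}.
By~\eqref{eq:hodge}, it remains to find in each case an integer~$1 \le j < d/2$ that satisfies~\eqref{eq:bound}.

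In case~\ref{it:fivefold} we take~$j = 2$; the right side of~\eqref{eq:bound} equals~$4$.

In case~\ref{it:range} we take~$j = \lfloor (d-1)/2 \rfloor \ge 3$.
Then~$d - j \le j + 2$, hence~$2(d-j) < j(j+1)$, and the right side of~\eqref{eq:bound} is less than
\begin{equation*}
d - j + 1 = \lfloor d/2 \rfloor + 2.
\end{equation*}
This is at most~$k$, because~$d \le 2k-3$.
\end{proof}

\section{The generic quadric}

In this section we work over~$\CC$.
Let~$U \subset \Sym^2V^\vee$ be a subspace of dimension~$k \ge 1$ and let~$K$ be the function field of~$\P(U)$.
The following proposition links the form~$\bq_U$ on~$V \otimes K$ to the preceding sections.
For~$j = 0$ it is a case of the version of the Amer--Brumer theorem proved by Colliot-Th\'el\`ene and Levine~\cite{CTL10}.

\begin{proposition}
\label{prop:witt}
If~$\bq_U$ vanishes on a $K$-subspace of dimension~$j+1$,
then~$X_U$ contains a $j$-dimensional subvariety of odd degree.
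\end{proposition}

\begin{proof}
The subspace defines a rational map~$\P(U) \dashrightarrow \Gr(j+1,V)$.
Let~$P$ be the closure of its graph, let~$\cL \subset V \otimes \cO_P$ be the pullback of the tautological bundle,
and let~$\Gamma \coloneqq \P_P(\cL)$ be the bundle of lines in~$\cL$.
This is a projective variety of dimension~$k - 1 + j$ with morphisms
\begin{equation*}
\rho \colon \Gamma \to \P(U)
\qquad\text{and}\qquad
\sigma \colon \Gamma \to \P(V).
\end{equation*}
We denote by~$H$ and~$h$ the pullbacks of the hyperplane classes of~$\P(U)$ and~$\P(V)$.
A general fiber of~$\rho$ is mapped by~$\sigma$ isomorphically onto a linear space of dimension~$j$,
hence~$H^{k-1}h^j = 1$.

The quadrics of~$U$ define a section of~$U^\vee \otimes \cO(2h)$ on~$\Gamma$ with zero scheme~$\sigma^{-1}(X_U)$.
Its image under the tautological epimorphism~$U^\vee \otimes \cO(2h) \to \cO(H + 2h)$
vanishes on the generic fiber of~$\rho$ by assumption, and hence everywhere.
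So it is a section of the kernel
\begin{equation*}
\cE \coloneqq \rho^*\big(\Omega_{\P(U)}(1)\big) \otimes \cO(2h),
\end{equation*}
a vector bundle of rank~$k-1$.
The localized top Chern class of this section (see~\cite[\S14.1]{F98})
is a $j$-dimensional cycle class on~$\sigma^{-1}(X_U)$ whose image on~$\Gamma$ is~$\rc_{k-1}(\cE) \cap [\Gamma]$.
Its pushforward to~$X_U$ has degree
\begin{equation*}
\rc_{k-1}(\cE) \cdot h^j
= \sum_{i=0}^{k-1} (-H)^i (2h)^{k-1-i} h^j
\equiv H^{k-1}h^j
= 1 \pmod 2.
\end{equation*}
Therefore, one of the components of a cycle that represents it has odd degree.
\end{proof}

\begin{corollary}
\label{cor:witt}
If~$U$ is very general, $d = n - k - 1$, and an integer~$1 \le j \le d$ satisfies~\eqref{eq:bound},
then~$\ri(U) \le j$.
\end{corollary}

\begin{proof}
Combine Proposition~\ref{prop:witt} with Corollary~\ref{cor:quadrics}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:witt}}]
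If~$n \le k$, then~$X_U$ is empty, so~$\ri(U) = 0$ by Proposition~\ref{prop:witt} with~$j = 0$.
From now on we assume that~$n > k$, so that~$X_U$ has dimension~$d = n - k - 1 \ge 0$.
Any point of~$X_U$ gives an isotropic vector, hence~$\ri(U) \ge 1$.

The inequality~$n < \tfrac32 k + 2$ is equivalent to~$k \ge 2d - 1$.
In this case~$X_U$ has no curves of odd degree: this is obvious if~$d = 0$, and it is Theorem~\ref{thm:curves} otherwise.
So~$\ri(U) = 1$ by Proposition~\ref{prop:witt}.

If~$n \ge \tfrac32 k + 2$, then~$k \le 2d-2$; in particular, $d \ge 2$.
By Lemma~\ref{lem:lines} there is a line in~$X_U$, hence~$\ri(U) \ge 2$.
Finally, the assumption~$4n < 7k + 12$ is equivalent to~$3k > 4(d-2)$, which is~\eqref{eq:bound} for~$j = 2$.
Thus~$\ri(U) = 2$ by Corollary~\ref{cor:witt}.
\end{proof}

\end{document}
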